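\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,fullpage,hyperref}

\newcommand{\TT}{\mathcal T}\newcommand{\BB}{\mathcal B}
\newcommand{\MM}{\mathcal M}\newcommand{\XX}{\mathcal X}
\newcommand{\ZZ}{\mathcal Z}\newcommand{\cS}{\mathcal S}
\newcommand{\II}{\mathcal I}\newcommand{\HH}{\mathcal H}
\newcommand{\RR}{\mathcal R}\newcommand{\NN}{\mathcal N}
\newcommand{\LL}{\mathcal L}\newcommand{\EE}{\mathcal E}
\newcommand{\T}{\mathbb T}\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}\newcommand{\N}{\mathbb N}
\newcommand{\bA}{\boldsymbol A}\newcommand{\bb}{\boldsymbol b}
\newcommand{\ff}{\boldsymbol f}
\newcommand{\uni}[1]{{\rm uni}(#1)}
\newcommand{\C}[1]{C_{\rm #1}}
\newcommand{\refine}{{\tt refine}}
\DeclareMathOperator{\level}{level}\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\err}{err}\DeclareMathOperator{\supp}{supp}
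\DeclareMathOperator{\res}{res}\DeclareMathOperator{\jmp}{jmp}
\DeclareMathOperator{\dvg}{div}\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Instance optimality of adaptive IGAFEM]{Adaptive IGAFEM with T-splines is instance optimal for every bulk parameter below one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the standard adaptive loop with D\"orfler marking for isogeometric discretizations of second-order elliptic, possibly non-symmetric, problems by analysis-suitable T-splines in 2D and 3D. Gantner and Praetorius proved optimal algebraic rates for sufficiently small bulk parameters $\theta$. We show that the same algorithm is instance optimal for every $0<\theta<1$: up to a factor that does not depend on the right-hand side, each computed mesh has no more elements than any mesh on which the same total error can be attained. The comparison includes all splines of maximal smoothness on arbitrary dyadic T-meshes. The result fails for $\theta=1$. The proof also applies to Lagrange elements of any degree on bisection meshes in any dimension.
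\end{abstract}

\maketitle

\section{Introduction}

\subsection{Optimality of adaptive isogeometric methods}
In isogeometric analysis \cite{HCB05}, the splines that describe the geometry also serve as finite element functions. Adaptive isogeometric finite element methods (IGAFEM) converge with optimal algebraic rates for hierarchical splines \cite{BG17,GHP17} and, by the work of Gantner and Praetorius \cite{GP20}, for analysis-suitable T-splines; see also the survey \cite{BGG22}. These results build on the theory of standard FEM \cite{Dor96,BDD04,Ste07,CKNS08,FFP14,CFPP14} and inherit two of its limitations. First, the bulk parameter $\theta$ of the D\"orfler criterion has to lie below a threshold. Second, only rates are compared. It is not excluded that, for a given tolerance, another mesh does the job with far fewer elements.

For standard FEM, there is progress on both points. Diening and Kreuzer \cite{DK21} showed that the threshold cannot be removed within the axioms of \cite{CFPP14}. Diening and Storn \cite{DS26} recently proved optimal rates for all $\theta<1$ for Lagrange elements and the Poisson problem. The stronger property that each computed mesh is nearly as good as the best mesh of comparable size is called \emph{instance optimality}. Diening, Kreuzer, and Stevenson \cite{DKS16} established it in 2D for a modified maximum strategy; see \cite{KS16,IP21} for extensions, again in 2D. For the unmodified maximum strategy, Li \cite{Li26} obtained optimal rates in any dimension under an interior node property. For the adaptive loop without coarsening, we know of no instance optimality result for D\"orfler marking, for three dimensions, or for splines.

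\subsection{Model problem}\label{sec:model}
Let $\Omega\subset\R^d$, $d\in\{2,3\}$, be a bounded Lipschitz domain with initial mesh $\TT_0$. As in \cite{GP20}, we seek $u\in H^1_0(\Omega)$ with
\begin{equation}\label{eq:problem}
\LL u:=-\dvg(\bA\nabla u)+\bb\cdot\nabla u+cu=f+\dvg\ff\quad\text{in }\Omega.
\end{equation}
The matrix $\bA$ is symmetric, uniformly positive definite, and of class $W^{1,\infty}$ on each $T\in\TT_0$, while $\bb$ and $c$ are merely bounded. The data satisfy $f\in L^2(\Omega)$ and, for all $T\in\TT_0$, $\ff|_T\in\boldsymbol H(\dvg,T)$ with square-integrable normal trace. We assume that
\[
a(w,v):=\int_\Omega\bA\nabla w\cdot\nabla v+(\bb\cdot\nabla w)v+cwv\,dx
\]
is elliptic on $H^1_0(\Omega)$, so that \eqref{eq:problem} has a unique weak solution.

\subsection{Outline and contributions}
Section~\ref{sec:method} describes the algorithm of \cite{GP20}, which we do not modify, and states our main result, Theorem~\ref{thm:main}. For every $0<\theta<1$, there are constants $\kappa,\C{opt}>0$ such that the computed meshes $\TT_\ell$ and their estimators $\eta_\ell$ satisfy
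\[
\eta_\star\le\kappa\,\eta_\ell\quad\Longrightarrow\quad\#\TT_{\ell+1}-\#\TT_0\le\C{opt}\,(\#\TT_\star-\#\TT_0)
\]
for all $\ell\in\N_0$ and all admissible meshes $\TT_\star$. This removes both limitations. The theorem also compares with splines on non-admissible T-meshes.

The proof in Section~\ref{sec:proof} rests on a localization estimate (Proposition~\ref{prop:loc}). If a refinement makes the estimator much smaller, then almost all of the old estimator lies within a bounded distance, in position and in level, of the newly bisected elements. The closest earlier statement is the \emph{estimator concentration} of \cite{DS26}, which bounds the cardinality of a set that carries most of the estimator, but does not say where this set lies. Knowing its position, we can use two refinements at once: the competitor $\TT_\star$, and the mesh that the algorithm itself computes a few steps later. The two resulting sets intersect in a set that satisfies the D\"orfler criterion, and an element can belong to these intersections only boundedly often. The localization estimate combines multilevel decompositions \cite{BPX90,Xu92,Osw94} (see \cite{CV20} for T-splines), Richardson iteration in frame coordinates \cite{Ste03}, and the classical idea of deriving decay of an inverse from polynomial approximation \cite{DMS84,Jaf90}.

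Section~\ref{sec:general} transfers the result to standard FEM in any dimension, to inexact solvers, and to the maximum strategy in the setting of \cite{Li26}. This strengthens the corresponding rate optimality results of \cite{DS26,Li26} to instance optimality.

\subsection{Notation}
We write $A\lesssim B$ if $A\le CB$ with a constant that depends only on $\TT_0$, the parametrization of $\Omega$, the polynomial degrees, the coefficients of $\LL$, and, where present, the marking parameters. Constants never depend on $f$, $\ff$, or the meshes under consideration. The symbol $\simeq$ stands for both inequalities, $\|\cdot\|$ is the norm of $L^2(\Omega)$, and $\|\cdot\|_{H^1}$ is that of $H^1(\Omega)$. Objects that belong to a mesh $\TT_\bullet$ carry its index. Elements are closed sets.

\section{The adaptive T-spline method}\label{sec:method}

\subsection{T-meshes}
Let $\widehat\Omega:=\prod_{i=1}^d(0,N_i)$ with $N_i\in\N$, and let $\gamma$ be a bi-Lipschitz map from the closure of $\widehat\Omega$ onto $\overline\Omega$. We assume that $\gamma$ is $C^2$ on each of the unit cubes that tile $\widehat\Omega$, and that $\gamma^{-1}$ is $C^2$ on their images. We identify boxes in $\widehat\Omega$ with their images under $\gamma$; measures and norms refer to $\Omega$. The unit cubes have level $0$ and form $\TT_0$. A box of level $k$ is bisected in direction $1+(k\bmod d)$ into two sons of level $k+1$. The boxes of level $k$ form the uniform mesh $\TT_{\uni k}$, and we put $\F:=\bigcup_{k\in\N_0}\TT_{\uni k}$.

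A \emph{T-mesh} $\TT_\bullet$ is a finite subset of $\F$ that covers $\overline\Omega$ without overlap. It is determined by its set of bisected elements
\[
\BB_\bullet:=\{Q\in\F:Q\supsetneq T\text{ for some }T\in\TT_\bullet\},\qquad\text{and}\qquad\#\BB_\bullet=\#\TT_\bullet-\#\TT_0 .
\]
We write $\TT_\bullet\preceq\TT_\circ$ if $\BB_\bullet\subseteq\BB_\circ$. The T-meshes with bisected elements $\BB_\bullet\cup\BB_\star$ and $\BB_\bullet\cap\BB_\star$ are denoted by $\TT_\bullet\vee\TT_\star$ and $\TT_\bullet\wedge\TT_\star$.

\subsection{Refinement}
Fix odd degrees $p_1,\dots,p_d\ge3$. For $Q\in\F$, let $\Box(Q)$ be the open box in parameter space that is concentric with $Q$ and whose $i$-th side is $\lambda_i$ times as long as that of $Q$. For $d=3$, let $\lambda_i:=2p_i+3$. For $d=2$, let $\lambda_i:=p_i$ if $i$ is the direction in which $Q$ is to be bisected, and $\lambda_i:=p_i+2$ otherwise. The \emph{neighbors} of $T\in\TT_\bullet$ are the elements of $\TT_\bullet$ that meet $\Box(T)$.

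Given $\MM\subseteq\TT_\bullet$, the routine $\refine(\TT_\bullet,\MM)$ of \cite{MP15,Mor16} forms the smallest superset of $\MM$ that contains, with each element, all its neighbors of lower level. It then bisects every element of this set once. The meshes obtained from $\TT_0$ by finitely many calls are \emph{admissible} and form the set $\T$. By \cite[Lemma~2.14]{MP15} and \cite[Lemma~3.5]{Mor16},
\begin{equation}\label{eq:neighbors}
\level(T')\ge\level(T)-1\quad\text{for all neighbors $T'$ of }T\in\TT_\bullet\in\T .
\end{equation}

\subsection{Spline spaces}
We use the T-splines of \cite[Section~2.1]{GP20}. Extend $\TT_\bullet\in\T$ to $\prod_i[-p_i,N_i+p_i]$ by layers of unit thickness, in which the subdivision of $\partial\widehat\Omega$ is continued. Let $z\in\prod_i[-\frac{p_i-1}2,N_i+\frac{p_i-1}2]$ be a vertex of the extended mesh. For each $i$, intersect the line through $z$ in direction $i$ with the facets orthogonal to it. Take the $p_i+2$ consecutive intersection points that have $z$ in the middle, and project their $i$-th coordinates onto $[0,N_i]$. These knot vectors define a tensor-product B-spline $\widehat B_{\bullet,z}$. The space $\XX_\bullet\subset H^1_0(\Omega)$ consists of the linear combinations of the functions $\widehat B_{\bullet,z}\circ\gamma^{-1}$ that vanish on $\partial\Omega$, and $U_\bullet\in\XX_\bullet$ is the Galerkin approximation of $u$.

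In particular, $\XX_{\uni k}$ is the full space of tensor-product splines of maximal smoothness with zero boundary values. For an arbitrary T-mesh $\TT_\star$, admissible or not, we also consider
\[
\ZZ_\star:=\Big\{V\in\bigcup_{k\in\N_0}\XX_{\uni k}:V\circ\gamma\text{ is a polynomial on each box of }\TT_\star\Big\}.
\]
This is the space of \emph{all} splines of the given degree and maximal smoothness on $\TT_\star$ that vanish on $\partial\Omega$.

\subsection{Error estimator and oscillations}
For a function $V$ that is piecewise $H^2$, let $\res(V):=f+\dvg\ff-\LL V$ be the elementwise residual, and let $\jmp(V):=[(\bA\nabla V+\ff)\cdot\nu]$ be the normal jump across element boundaries. For $T\in\TT_\bullet\in\T$, the refinement indicator is given by
\[
\eta_\bullet(T)^2:=|T|^{2/d}\|\res(U_\bullet)\|^2_{L^2(T)}+|T|^{1/d}\|\jmp(U_\bullet)\|^2_{L^2(\partial T\cap\Omega)} .
\]
We set $\eta_\bullet(\cS)^2:=\sum_{T\in\cS}\eta_\bullet(T)^2$ and $\eta_\bullet:=\eta_\bullet(\TT_\bullet)$. On any T-mesh, the oscillations and the total error are defined by
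\begin{align*}
\osc_\bullet(V)^2&:=\sum_{T\in\TT_\bullet}\Big(|T|^{2/d}\min_P\|\res(V)-P\|^2_{L^2(T)}+|T|^{1/d}\sum_E\min_P\|\jmp(V)-P\|^2_{L^2(E)}\Big),\\
\err_\bullet(V)&:=\|u-V\|_{H^1}+\osc_\bullet(V).
\end{align*}
Here $E$ runs over the $(d-1)$-dimensional intersections of $T$ with other elements, and $P\circ\gamma$ runs over the tensor-product polynomials of some fixed degree. According to \cite[Theorem~2.11(i)--(ii)]{GP20}, the estimator is efficient and reliable:
\begin{equation}\label{eq:releff}
\C{eff}^{-1}\,\eta_\bullet\le\inf_{V\in\XX_\bullet}\err_\bullet(V)\le\err_\bullet(U_\bullet)\le\C{rel}\,\eta_\bullet\quad\text{for all }\TT_\bullet\in\T .
\end{equation}

\subsection{Adaptive algorithm}
The following loop is \cite[Algorithm~2.7]{GP20}.

\begin{algorithm}\label{alg}
Given $0<\theta\le1$ and $\C{min}\ge1$, do the following for $\ell=0,1,2,\dots$
\begin{itemize}
\item[\rm(i)] Solve for $U_\ell\in\XX_\ell$ and evaluate the indicators $\eta_\ell(T)$, $T\in\TT_\ell$.
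\item[\rm(ii)] Select $\MM_\ell\subseteq\TT_\ell$ such that
\begin{gather}
\theta\,\eta_\ell^2\le\eta_\ell(\MM_\ell)^2,\label{eq:bulk}\\
\#\MM_\ell\le\C{min}\,\#\RR\quad\text{for all }\RR\subseteq\TT_\ell\text{ with }\theta\,\eta_\ell^2\le\eta_\ell(\RR)^2.\label{eq:minimal}
\end{gather}
\item[\rm(iii)] Put $\TT_{\ell+1}:=\refine(\TT_\ell,\MM_\ell)$.
\end{itemize}
\end{algorithm}

\subsection{Main result}
For $s>0$, let
\[
\|u\|_{\mathbb A_s}:=\sup_{N\in\N_0}(N+1)^s\min\{\eta_\star:\TT_\star\in\T,\ \#\TT_\star-\#\TT_0\le N\}.
\]

\begin{theorem}\label{thm:main}
Let $0<\theta<1$ and $\C{min}\ge1$ be arbitrary. There exist $\C{lin},\C{opt}\ge1$ and $0<q_{\rm lin},\kappa<1$ such that Algorithm~\ref{alg} has the following properties for all $\ell\in\N_0$.
\begin{itemize}
\item[\rm(i)] The estimator converges linearly: $\eta_{\ell+j}\le\C{lin}\,q_{\rm lin}^j\,\eta_\ell$ for all $j\in\N_0$.
\item[\rm(ii)] The meshes are instance optimal: every $\TT_\star\in\T$ with $\eta_\star\le\kappa\,\eta_\ell$ satisfies
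\[
\#\TT_{\ell+1}-\#\TT_0\le\C{opt}\,(\#\TT_\star-\#\TT_0).
\]
\item[\rm(iii)] For every $\Lambda>0$, there is a constant $C_\Lambda$ such that
\[
\err_\star(V)\le\Lambda\err_\ell(U_\ell)\quad\Longrightarrow\quad\#\TT_{\ell+1}\le C_\Lambda\,\#\TT_\star .
\]
This holds for all $\TT_\star\in\T$ and $V\in\XX_\star$, and also for all T-meshes $\TT_\star$ and $V\in\ZZ_\star$.
\item[\rm(iv)] Every possible rate is attained: for all $s>0$,
\[
(\#\TT_\ell-\#\TT_0+1)^s\,\eta_\ell\le\kappa^{-1}(2\C{opt})^s\,\|u\|_{\mathbb A_s}.
\]
\end{itemize}
The constants depend only on $\TT_0$, $\gamma$, the polynomial degrees, the coefficients of $\LL$, $\theta$, and $\C{min}$, and $C_\Lambda$ also depends on $\Lambda$. They are independent of $f$, $\ff$, $\ell$, and $\TT_\star$.
\end{theorem}

\begin{remark}
Theorem~2.11 of \cite{GP20} contains {\rm(i)} and, for small $\theta$, an estimate of the form {\rm(iv)}. For non-symmetric $\LL$, its constants depend on the sequence $(U_\ell)$. That this dependence can be avoided follows from Feischl's work \cite{Fei22}. The new assertions are {\rm(ii)}, {\rm(iii)}, and the range of $\theta$ in {\rm(iv)}.
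\end{remark}

\begin{remark}
Assertion {\rm(ii)} carries information that no rate can express. If, for instance, $u\in\XX_\star$ for some $\TT_\star\in\T$, then $\eta_\star=0$. Each step with $\eta_\ell>0$ adds an element. Hence the algorithm finds $u$ exactly after finitely many steps, having added at most $\C{opt}(\#\TT_\star-\#\TT_0)$ elements.
\end{remark}

The theorem cannot be improved in the following two respects.

\begin{proposition}\label{prop:sharp}
Let $\LL=-\Delta$ and let $\gamma$ be the identity. Then Theorem~\ref{thm:main}{\rm(ii)} is false for $\theta=1$. For every $\theta$, it also becomes false if $\#\TT_{\ell+1}$ is replaced by the cumulative cost $\sum_{j\le\ell}\#\TT_j$.
\end{proposition}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Sections~\ref{sec:M}--\ref{sec:S} list the properties of the discretization that we need and verify them for T-splines. Sections~\ref{sec:linear}--\ref{sec:count} use only these properties and \eqref{eq:releff}.

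For $\cS\subseteq\TT_\bullet$, let $\Pi_\bullet^0(\cS):=\cS$, and let $\Pi_\bullet^{n+1}(\cS)$ consist of the elements of $\TT_\bullet$ that intersect an element of $\Pi_\bullet^n(\cS)$. We put $\pi_\bullet^n(\cS):=\bigcup\Pi_\bullet^n(\cS)$ and omit the braces if $\cS=\{T\}$. Since $\pi_\bullet^{n+1}(T)$ is a neighborhood of $\pi_\bullet^n(T)$ in $\overline\Omega$, any two meshes satisfy
\begin{equation}\label{eq:samepatch}
\Pi_\bullet^n(T)\subseteq\TT_\circ\quad\Longrightarrow\quad\Pi_\circ^n(T)=\Pi_\bullet^n(T).
\end{equation}

\subsection{Mesh properties}\label{sec:M}
Let $h_k:=2^{-k/d}$. There are $0<q_{\rm son}<1$ and $m_0\in\N$ with the following properties.
\begin{itemize}
\item[(M1)] \textbf{Shape regularity.} Every $T\in\F$ of level $k$ satisfies ${\rm diam}(T)\simeq|T|^{1/d}\simeq h_k$, its sons have measure at most $q_{\rm son}|T|$, and
$\|v\|^2_{L^2(\partial T)}\lesssim h_k^{-1}\|v\|^2_{L^2(T)}+h_k\|\nabla v\|^2_{L^2(T)}$ for $v\in H^1(T)$.
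\item[(M2)] \textbf{Grading.} The levels of intersecting elements of an admissible mesh differ by at most $m_0$.
\end{itemize}
Property (M1) is clear for boxes and is preserved by $\gamma$. Intersecting elements are neighbors of each other, so that \eqref{eq:neighbors} gives (M2) with $m_0=1$.

We call $Q,Q'\in\F$ \emph{adjacent} if they intersect and their levels differ by at most $m_0$. Let $\delta$ be the distance in the resulting graph on $\F$. It does not depend on any mesh. Distances between sets are defined by taking the infimum. By (M1), the graph has bounded degree, so that
\begin{equation}\label{eq:ball}
C(r):=\sup_{Q\in\F}\#\{Q'\in\F:\delta(Q,Q')\le r\}<\infty\quad\text{for all }r\in\N.
\end{equation}
Passing to ancestors of the finer element, we see that
\begin{equation}\label{eq:touch}
\delta(Q,Q')\le|\level(Q)-\level(Q')|+1\quad\text{if }Q\cap Q'\ne\emptyset .
\end{equation}
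Finally, (M2) shows for $T\in\TT_\bullet\in\T$ and $T'\in\Pi^n_\bullet(T)$ that
\begin{equation}\label{eq:patch}
\delta(T,T')\le n\quad\text{and}\quad|\level(T)-\level(T')|\le nm_0 .
\end{equation}
In particular, patches of fixed order have bounded overlap.

\subsection{Refinement properties}\label{sec:R}
\begin{itemize}
\item[(R1)] \textbf{Lattice structure.} The uniform meshes are admissible, and $\T$ is closed under $\vee$ and $\wedge$.
\item[(R2)] \textbf{Closure estimate.} A call of $\refine$ bisects all marked elements and multiplies the number of elements by at most $\C{son}$. If $\TT_{j+1}=\refine(\TT_j,\MM_j)$ for $j=0,\dots,\ell$ with arbitrary $\MM_j\subseteq\TT_j$, then $\#\TT_{\ell+1}-\#\TT_0\le\C{clos}\sum_{j=0}^\ell\#\MM_j$.
\end{itemize}
Property (R2) holds with $\C{son}=2$ by \cite[Section~6]{MP15} and \cite[Section~7]{Mor16}.

\subsection*{Verification of (R1)}
Call a T-mesh $\TT_\bullet$ \emph{closed} if, for all $Q\in\BB_\bullet$, every $Q'\in\F$ that meets $\Box(Q)$ and has lower level than $Q$ belongs to $\BB_\bullet$. Equivalently, no element of $\TT_\bullet$ that meets $\Box(Q)$ has lower level than $Q$. When $\refine$ bisects $Q$, it also bisects the coarser neighbors of $Q$, which are only one level coarser by \eqref{eq:neighbors}. Thus admissible meshes are closed.

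Conversely, let $\TT_\bullet\in\T$, and let $\TT_\circ\succeq\TT_\bullet$ be closed. Any $Q$ of minimal level in $\BB_\circ\setminus\BB_\bullet$ belongs to $\TT_\bullet$ and has no coarser neighbor there. Hence $\refine(\TT_\bullet,\{Q\})$ bisects only $Q$. By induction, $\TT_\circ$ arises from $\TT_\bullet$ by finitely many calls of $\refine$. For $\TT_\bullet=\TT_0$, this shows that closed meshes are admissible. Uniform meshes are closed, and closedness is preserved under unions and intersections of the sets $\BB_\bullet$. This proves (R1). It also shows that $\preceq$ agrees on $\T$ with the refinement relation of \cite{GP20}.

\subsection{Space properties}\label{sec:S}
There are $n_0\in\N$ and linear projections $J_\bullet$ from $L^2(\Omega)$ onto $\XX_\bullet$ such that the following holds for all admissible $\TT_\bullet\preceq\TT_\circ$ and all $T\in\TT_\bullet$.
\begin{itemize}
\item[(S1)] \textbf{Inverse estimates.} If $V\in\XX_\bullet$ and $k=\level(T)$, then $V|_T\in H^2(T)$ and $h_k^2\|V\|_{H^2(T)}\lesssim h_k\|V\|_{H^1(T)}\lesssim\|V\|_{L^2(T)}$.
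\item[(S2)] \textbf{Nestedness.} It holds that $\XX_\bullet\subseteq\XX_\circ$.
\item[(S3)] \textbf{Local stability.} For $v\in L^2(\Omega)$, it holds that $\|J_\bullet v\|_{L^2(T)}\lesssim\|v\|_{L^2(\pi_\bullet^{n_0}(T))}$.
\item[(S4)] \textbf{Local reproduction.} If $V\in\XX_\circ$ and $\Pi_\bullet^{n_0}(T)\subseteq\TT_\circ$, then $J_\bullet V=V$ on $T$.
\item[(S5)] \textbf{Affine functions.} If $\TT_\bullet$ is uniform, $\pi_\bullet^{n_0}(T)\cap\partial\Omega=\emptyset$, and $v\circ\gamma$ is affine, then $J_\bullet v=v$ on $T$.
\end{itemize}

\subsection*{Verification of (S1)--(S5)}
We take the Scott--Zhang-type operator of \cite[Section~3.3]{GP20}. Properties (S1) and (S2) are stated there under the same names. Property (S3) is \cite[Lemmas~2.5 and~3.3]{GP20}, and (S4) combines the properties (S3) and (S4) of that paper. The operator is the expansion in the B-splines $\widehat B_{\bullet,z}$ by means of dual functionals, in which the B-splines with non-zero trace are omitted. On a uniform mesh, affine functions lie in the span of all B-splines. By \cite[Lemma~2.5]{GP20}, a B-spline that overlaps $T$ is supported in $\pi_\bullet^{n_0}(T)$. So none of the omitted B-splines overlaps $T$ if this patch avoids the boundary, which proves (S5).

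\medskip
We note two consequences. First, for $T\in\TT_\bullet\in\T$,
\begin{equation}\label{eq:coarse}
J_\bullet Y=Y\text{ on }T\quad\text{if }Y\in\XX_{\uni i}\text{ and }\level(T)\ge i+n_0m_0 .
\end{equation}
Indeed, by \eqref{eq:patch} we may apply (S4) with $\TT_\circ:=\TT_\bullet\vee\TT_{\uni i}$, which contains all elements of $\TT_\bullet$ of level at least $i$. Second, the following classical estimate holds.

\begin{lemma}\label{lem:jackson}
All $v\in H^1_0(\Omega)$ satisfy $\sum_{k\ge0}h_k^{-2}\|v-J_{\uni k}v\|^2\lesssim\|v\|^2_{H^1}$.
\end{lemma}

\begin{proof}
By a change of variables, we may assume that $\gamma$ is the identity. Extend $v$ by zero, and let $v_k$ be obtained by restricting the Fourier transform of $v$ to $\{|\xi|\le h_k^{-1}\}$. Let $T\in\TT_{\uni k}$, and let $B_T\supseteq\pi^{n_0}_{\uni k}(T)$ be a ball of radius $\simeq h_k$. If the patch avoids $\partial\Omega$, then (S3), (S5), and the Bramble--Hilbert lemma give
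\[
\|v-J_{\uni k}v\|_{L^2(T)}\lesssim\|v-v_k\|_{L^2(B_T)}+h_k^2\|D^2v_k\|_{L^2(B_T)} .
\]
Otherwise, we bound the left-hand side by $\|v\|_{L^2(B_T)}$, and $B_T$ lies within distance $Ch_k$ of $\partial\Omega$. For fixed $k$, the balls have bounded overlap. Plancherel's theorem and summation of geometric series show that
\[
\sum_k\big(h_k^{-2}\|v-v_k\|^2_{L^2(\R^d)}+h_k^2\|D^2v_k\|^2_{L^2(\R^d)}\big)\lesssim\|\nabla v\|^2 .
\]
The boundary terms sum to at most a multiple of $\|v/\dist(\cdot,\partial\Omega)\|^2$, and Hardy's inequality concludes the proof.
\end{proof}

\subsection{Estimator properties and linear convergence}\label{sec:linear}
For $V\in\XX_\circ$ and $\cS\subseteq\TT_\circ\in\T$, define the seminorm $\rho(\,\cdot\,;\cS)$ by
\[
\rho(V;\cS)^2:=\sum_{T\in\cS}\Big(|T|^{2/d}\|\LL V\|^2_{L^2(T)}+|T|^{1/d}\|[\bA\nabla V\cdot\nu]\|^2_{L^2(\partial T\cap\Omega)}\Big).
\]
Properties (M1), (M2), and (S1) imply that
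\begin{equation}\label{eq:rho}
\rho(V;\TT_\circ)\lesssim\|V\|_{H^1}.
\end{equation}
Let $\TT_\bullet\preceq\TT_\circ$ be admissible and $W:=U_\circ-U_\bullet$. As usual \cite{CKNS08}, the triangle inequality and the fact that $\jmp(U_\bullet)$ vanishes inside the elements of $\TT_\bullet$ give
\begin{align}
\eta_\bullet(\cS)&\le\eta_\circ(\cS)+\rho(W;\cS)\quad\text{for }\cS\subseteq\TT_\bullet\cap\TT_\circ,\label{eq:stab}\\
\eta_\circ&\le\big(\eta_\bullet^2-(1-q_{\rm son}^{1/d})\,\eta_\bullet(\TT_\bullet\setminus\TT_\circ)^2\big)^{1/2}+\rho(W;\TT_\circ).\label{eq:red}
\end{align}
With C\'ea's lemma, \eqref{eq:releff}, and \eqref{eq:rho}, we obtain a constant $\C{mon}\ge1$ such that
\begin{equation}\label{eq:mon}
\|u-U_\circ\|_{H^1}+\|W\|_{H^1}\lesssim\eta_\bullet\qquad\text{and}\qquad\eta_\circ\le\C{mon}\,\eta_\bullet .
\end{equation}
The next lemma proves Theorem~\ref{thm:main}(i). It uses the observation of \cite{Fei22} that a sublinear bound for the sum of the squared Galerkin increments suffices.

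\begin{lemma}\label{lem:linear}
Let $0<\theta\le1$. There are $\C{lin}\ge1$ and $0<q_{\rm lin}<1$ such that every increasing sequence $(\TT_j)$ in $\T$ with $\theta\eta_j^2\le\eta_j(\TT_j\setminus\TT_{j+1})^2$, starting from any admissible mesh, satisfies $\eta_{\ell+j}\le\C{lin}q_{\rm lin}^j\eta_\ell$ for all $\ell,j$.
\end{lemma}

\begin{proof}
Equip $H^1_0(\Omega)$ with the symmetric part $(\cdot,\cdot)_a$ of $a$ as scalar product. Then $a(v,w)=(v+Kv,w)_a$ with a skew-adjoint operator $K$, which is compact by Rellich's theorem. Let $s_1\ge s_2\ge\dots$ be its singular values. Let $P_j$ be the orthogonal projection onto $\XX_{j+1}\ominus\XX_j$, and put $e_j:=u-U_j$ and $W_j:=U_{j+1}-U_j$. For $j\ge\ell$, Galerkin orthogonality and $P_je_j=P_je_\ell$ give
\[
\|W_j\|_a^2=a(e_j,W_j)=a(e_j,P_jW_j)=(P_je_\ell+P_jKe_j,W_j)_a .
\]
If $P_j\ne0$, the operator norm of $P_jK$ equals that of $KP_j$, and hence equals $\|K\phi_j\|_a$ for a unit vector $\phi_j$ in the range of $P_j$. These vectors are orthonormal. Ky Fan's inequality and \eqref{eq:mon} therefore yield
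\[
\sum_{j=\ell}^{\ell+n-1}\|W_j\|_a^2\lesssim\Big(1+\sum_{i=1}^ns_i^2\Big)\eta_\ell^2 .
\]
By \eqref{eq:rho} and \eqref{eq:red}, we have $\eta_{j+1}\le q\eta_j+C\|W_j\|_a$ with some $q<1$. Together with \eqref{eq:mon}, this shows that
\[
n\,\eta_{\ell+n}^2\lesssim\sum_{j=\ell}^{\ell+n}\eta_j^2\lesssim\eta_\ell^2+\sum_{j=\ell}^{\ell+n-1}\|W_j\|_a^2\lesssim\Big(1+\sum_{i=1}^ns_i^2\Big)\eta_\ell^2 .
\]
Since $s_i\to0$, there is a fixed $n$ with $\eta_{\ell+n}\le\eta_\ell/2$ for all $\ell$. Iterating this and using \eqref{eq:mon} once more, we conclude the proof.
\end{proof}

\subsection{A multilevel decomposition}\label{sec:multi}
Fix $\TT_\circ\in\T$. By (R1), its truncations $\TT_{\circ,k}:=\TT_\circ\wedge\TT_{\uni k}$ are admissible. Let $\II_k$ be the set of elements of level $k$ in $\TT_{\circ,k}$. The other elements of $\TT_{\circ,k}$ have lower level and belong to both $\TT_\circ$ and $\TT_{\circ,k-1}$. The set $\II:=\bigcup_k\II_k$ is finite. For $Q\in\II_k$, let
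\[
\XX_Q:=\{V\in\XX_{\circ,k}:V=0\text{ outside of }\pi^{2n_0}_{\circ,k}(Q)\}\subseteq\XX_\circ\cap\XX_{\uni k}.
\]
We define the Hilbert space $\HH:=\prod_{Q\in\II}\XX_Q$ and the operator $\Sigma:\HH\to\XX_\circ$ by
\[
\|x\|_\HH^2:=\sum_kh_k^{-2}\sum_{Q\in\II_k}\|x_Q\|^2\qquad\text{and}\qquad\Sigma x:=\sum_{Q\in\II}x_Q ,
\]
and we write $\supp x:=\{Q\in\II:x_Q\ne0\}$. All constants in the following three lemmas are independent of $\TT_\circ$.

\begin{lemma}\label{lem:onto}
For every $V\in\XX_\circ$, there is $x\in\HH$ with $\Sigma x=V$ and $\|x\|_\HH\lesssim\|V\|_{H^1}$.
\end{lemma}

\begin{proof}
Let $J_k:=J_{\circ,k}$, $J_{-1}:=0$, and $V_k:=(J_k-J_{k-1})V\in\XX_{\circ,k}$. Then $V=\sum_kV_k$.

\noindent\textbf{Step 1:} We show that $V_k$ vanishes outside of $\pi^{n_0}_{\circ,k}(\II_k)$. If $T\in\TT_{\circ,k}\setminus\Pi^{n_0}_{\circ,k}(\II_k)$, then $\Pi^{n_0}_{\circ,k}(T)$ contains no element of level $k$. It is thus a subset of $\TT_{\circ,k-1}\cap\TT_\circ$. By \eqref{eq:samepatch} and (S4), we have $J_kV=V=J_{k-1}V$ on $T$.

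\noindent\textbf{Step 2:} Let $m:=2n_0m_0+1$. Put $Y_k:=J_{\uni{k-m}}V$ for $k\ge m$ and $Y_k:=0$ otherwise. By \eqref{eq:patch}, each $T\in\Pi^{n_0}_{\circ,k}(\II_k)$ has level at least $k-n_0m_0$, and the element of $\TT_{\circ,k-1}$ that contains it has level at least $k-n_0m_0-1$. Hence \eqref{eq:coarse} gives $V_k=(J_k-J_{k-1})(V-Y_k)$ on $T$. With Step~1, (S3), and Lemma~\ref{lem:jackson}, we obtain
\[
\sum_kh_k^{-2}\|V_k\|^2\lesssim\sum_kh_k^{-2}\|V-Y_k\|^2\lesssim\|V\|^2_{H^1}.
\]

\noindent\textbf{Step 3:} Partition $\pi^{n_0}_{\circ,k}(\II_k)$ into measurable sets $\omega_Q\subseteq\pi^{n_0}_{\circ,k}(Q)$, $Q\in\II_k$, and let $x_Q:=J_k(1_{\omega_Q}V_k)$. Then $\sum_{Q\in\II_k}x_Q=J_kV_k=V_k$. By (S3), we have $x_Q\in\XX_Q$ and $\sum_{Q\in\II_k}\|x_Q\|^2\lesssim\|V_k\|^2$.
\end{proof}

\begin{lemma}\label{lem:decay}
It holds that $\|\Sigma x\|_{H^1}\lesssim\|x\|_\HH$. Moreover, for every $\sigma>0$, there is $D\in\N$ such that, for all $x,y\in\HH$ and $\cS\subseteq\TT_\circ$,
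\begin{align}
|a(\Sigma x,\Sigma y)|&\le\sigma\|x\|_\HH\|y\|_\HH&&\text{if }\delta(\supp x,\supp y)>D,\label{eq:decay-a}\\
\rho(\Sigma x;\cS)&\le\sigma\|x\|_\HH&&\text{if }\delta(\supp x,\cS)>D.\label{eq:decay-rho}
\end{align}
\end{lemma}

\begin{proof}
We abbreviate $\mu:=2^{-1/(2d)}<1$.

\noindent\textbf{Step 1:} Let $i\le j$, $v\in\XX_{\uni i}$, and $w\in\XX_{\uni j}$. Let $\Gamma_i$ be the union of the interior facets of $\TT_{\uni i}$, so that $\Gamma_i\subseteq\Gamma_j$. By (M1) and (S1),
\[
\|v\|_{H^2(\Omega\setminus\Gamma_i)}\lesssim h_i^{-2}\|v\|,\quad
\|[\bA\nabla v\cdot\nu]\|_{L^2(\Gamma_i)}\lesssim h_i^{-3/2}\|v\|,\quad
\|w\|_{L^2(\Gamma_j)}\lesssim h_j^{-1/2}\|w\| .
\]
Let $\widetilde a$ be the form $a$ with $\bb$ replaced by some $\widetilde\bb\in C_c^\infty(\Omega)^d$. Integration by parts on the elements of $\TT_{\uni i}$ moves all derivatives onto $v$ and yields the strengthened Cauchy--Schwarz inequality
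\begin{equation}\label{eq:scs}
|\widetilde a(v,w)|+|\widetilde a(w,v)|\le C(\widetilde\bb)\,\mu^{j-i}\,\big(h_i^{-1}\|v\|\big)\big(h_j^{-1}\|w\|\big).
\end{equation}
The same bound, with a uniform constant, holds for the principal part of $a$ alone. Let $\cS_j$ be the set of elements of level $j$ in $\cS$. Since $[\bA\nabla v\cdot\nu]$ vanishes off $\Gamma_i$, we also have
\begin{equation}\label{eq:rho-level}
\rho(v;\cS_j)\lesssim h_jh_i^{-2}\|v\|+h_j^{1/2}h_i^{-3/2}\|v\|\lesssim\mu^{j-i}h_i^{-1}\|v\| .
\end{equation}

\noindent\textbf{Step 2:} For $x\in\HH$, let $x_i:=\sum_{Q\in\II_i}x_Q\in\XX_{\uni i}$. The bounded overlap of the patches gives $\sum_ih_i^{-2}\|x_i\|^2\lesssim\|x\|_\HH^2$. We apply \eqref{eq:scs} to the principal part and use Young's convolution inequality. This shows $\|\nabla\Sigma x\|\lesssim\|x\|_\HH$, and Friedrichs' inequality proves the first assertion.

\noindent\textbf{Step 3:} Let $C_0:=(4n_0+1)(m_0+1)$ and $D>2C_0$. By Step~2 and the H\"older and Sobolev inequalities, we can fix $\widetilde\bb$ so close to $\bb$ in $L^{\max\{d,3\}}(\Omega)$ that
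\[
|(a-\widetilde a)(\Sigma x,\Sigma y)|\le\tfrac\sigma2\|x\|_\HH\|y\|_\HH\quad\text{for all }x,y\in\HH.
\]
If $Q\in\II_i$ and $Q'\in\II_j$ are such that $\pi^{2n_0}_{\circ,i}(Q)$ and $\pi^{2n_0}_{\circ,j}(Q')$ intersect, then \eqref{eq:touch} and \eqref{eq:patch} show that $\delta(Q,Q')\le|i-j|+C_0$. Under the hypothesis of \eqref{eq:decay-a}, we thus have $\widetilde a(x_i,y_j)=0$ unless $|i-j|>D-C_0$. By \eqref{eq:scs} and Young's inequality,
\[
|\widetilde a(\Sigma x,\Sigma y)|\lesssim C(\widetilde\bb)\,\mu^{D-C_0}\|x\|_\HH\|y\|_\HH .
\]
This proves \eqref{eq:decay-a} for large $D$.

\noindent\textbf{Step 4:} Suppose that $T\in\cS_j$ intersects $\pi^{2n_0}_{\circ,i}(Q)$ for some $Q\in\II_i$. As before, $\delta(Q,T)\le|i-j|+C_0$. Moreover, $T$ is contained in an element of $\Pi^{2n_0+1}_{\circ,i}(Q)$, whence $j\ge i-C_0$. Under the hypothesis of \eqref{eq:decay-rho}, we thus have $\rho(x_i;\cS_j)=0$ unless $j-i>D-C_0$. With \eqref{eq:rho-level}, it follows that
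\[
\rho(\Sigma x;\cS)^2\lesssim\sum_j\Big(\sum_{i<j-D+C_0}\mu^{j-i}h_i^{-1}\|x_i\|\Big)^2\lesssim\mu^{2(D-C_0)}\|x\|_\HH^2 .
\]
This proves \eqref{eq:decay-rho} for large $D$.
\end{proof}

\begin{lemma}\label{lem:old}
Let $\TT_\bullet\preceq\TT_\circ$ be admissible. If $Q\in\II$ satisfies $\delta(Q,\BB_\circ\setminus\BB_\bullet)>r_0:=4n_0+1$, then $\XX_Q\subseteq\XX_\bullet$.
\end{lemma}

\begin{proof}
Let $Q\in\II_k$, and note that $\TT_{\bullet,k}:=\TT_\bullet\wedge\TT_{\uni k}\preceq\TT_{\circ,k}$. The father of any element of $\TT_{\circ,k}\setminus\TT_{\bullet,k}$ belongs to $\BB_\circ\setminus\BB_\bullet$. By the hypothesis and \eqref{eq:patch}, no such element lies in $\Pi^{4n_0}_{\circ,k}(Q)$. According to \eqref{eq:samepatch}, the patches of $Q$ up to order $4n_0$ are therefore the same in both truncated meshes.

Let $V\in\XX_Q$ and $T\in\TT_{\bullet,k}$. If $T\in\Pi^{3n_0}_{\bullet,k}(Q)$, then (S4) gives $J_{\bullet,k}V=V$ on $T$. Otherwise, $V$ vanishes on $\pi^{n_0}_{\bullet,k}(T)$, and (S3) gives $J_{\bullet,k}V=0=V$ on $T$. Hence $V\in\XX_{\bullet,k}\subseteq\XX_\bullet$.
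\end{proof}

\subsection{Localization of the estimator}

\begin{proposition}\label{prop:loc}
For every $\varepsilon>0$, there is $r\in\N$ such that all admissible meshes $\TT_\bullet\preceq\TT_\circ$ satisfy
\[
\eta_\bullet\big(\{T\in\TT_\bullet:\delta(T,\BB_\circ\setminus\BB_\bullet)>r\}\big)\le\eta_\circ+\varepsilon\,\eta_\bullet .
\]
\end{proposition}

\begin{proof}
Put $\NN:=\BB_\circ\setminus\BB_\bullet$ and $W:=U_\circ-U_\bullet$. For $t\in\N$, let $\chi_t$ be the orthogonal projection in $\HH$ that keeps the components $x_Q$ with $\delta(Q,\NN)>t$ and sets the others to zero.

\noindent\textbf{Step 1:} We write $W$ as the solution of a well-conditioned equation. Define $G:\HH\to\HH$ by $(Gx,y)_\HH:=a(\Sigma x,\Sigma y)$. It vanishes on $\ker\Sigma$ and maps into $\HH_0:=(\ker\Sigma)^\perp$. Lemmas~\ref{lem:onto} and~\ref{lem:decay} show that $\Sigma$ maps $\HH_0$ onto $\XX_\circ$ with $\|\Sigma y\|_{H^1}\simeq\|y\|_\HH$. Hence there are uniform constants $0<\alpha<\beta$ such that $G$ has norm at most $\beta$ and $(Gy,y)_\HH\ge\alpha\|y\|_\HH^2$ on $\HH_0$. Let
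\[
\tau:=\alpha/\beta^2,\qquad R:=I-\tau G,\qquad q:=(1-\alpha^2/\beta^2)^{1/2}<1 .
\]
Then $R$ is the identity on $\ker\Sigma$, and it maps $\HH_0$ into itself with norm at most $q$. In particular, $R$ has norm at most one on $\HH$.

Let $x\in\HH_0$ satisfy $\Sigma x=W$, and put $g:=Gx$. By \eqref{eq:mon}, we have $\|x\|_\HH\lesssim\eta_\bullet$. Since $a(W,\cdot)$ vanishes on $\XX_\bullet$, Lemma~\ref{lem:old} shows that $\chi_{r_0}g=0$.

\noindent\textbf{Step 2:} We show that $x$ is concentrated near $\NN$. Let $\sigma>0$, and take $D$ from Lemma~\ref{lem:decay}. By \eqref{eq:decay-a}, the operator $\chi_{t+D}R(I-\chi_t)=-\tau\chi_{t+D}G(I-\chi_t)$ has norm at most $\tau\sigma$. Therefore,
\[
\|\chi_{t+D}Ry\|_\HH\le\|\chi_ty\|_\HH+\tau\sigma\|y\|_\HH\quad\text{for all }y\in\HH .
\]
By induction, $\|\chi_{r_0+nD}R^ng\|_\HH\le n\tau\sigma\|g\|_\HH$ for all $n\in\N_0$. Let $L\in\N$ and $t:=r_0+LD$. From the identity $x=R^Lx+\tau\sum_{n<L}R^ng$, we infer that
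\[
\|\chi_tx\|_\HH\le\big(q^L+L^2\tau^2\beta\sigma\big)\|x\|_\HH .
\]

\noindent\textbf{Step 3:} Let $r:=t+D$ and $\cS:=\{T\in\TT_\bullet:\delta(T,\NN)>r\}$. Since $\TT_\bullet\setminus\TT_\circ\subseteq\NN$, we have $\cS\subseteq\TT_\bullet\cap\TT_\circ$. The estimates \eqref{eq:rho} and \eqref{eq:decay-rho} yield
\[
\rho(W;\cS)\le\rho(\Sigma\chi_tx;\TT_\circ)+\rho(\Sigma(I-\chi_t)x;\cS)\lesssim\|\chi_tx\|_\HH+\sigma\|x\|_\HH\lesssim(q^L+L^2\sigma)\,\eta_\bullet,
\]
where the hidden constants do not depend on $L$ or $\sigma$. Choosing first $L$ large and then $\sigma$ small, we achieve $\rho(W;\cS)\le\varepsilon\eta_\bullet$. The assertion now follows from \eqref{eq:stab}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}(ii) and (iv)}\label{sec:count}
Let $\varepsilon:=((1-\theta)/8)^{1/2}$, and take $r$ from Proposition~\ref{prop:loc}. By Lemma~\ref{lem:linear}, there is a fixed $n\in\N$ with $\eta_{j+n}\le\varepsilon\eta_j$ for all $j$. Put $\kappa:=\varepsilon/\C{mon}^2$, and let $\TT_\star\in\T$ satisfy $\eta_\star\le\kappa\eta_\ell$.

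\noindent\textbf{Step 1:} For $j\le\ell$, we claim that
\[
\RR_j:=\{T\in\TT_j:\delta(T,\BB_\star)\le r\ \text{ and }\ \delta(T,\BB_{j+n}\setminus\BB_j)\le r\}
\]
satisfies the D\"orfler criterion. The mesh $\TT_\circ:=\TT_j\vee\TT_\star$ is admissible, and $\BB_\circ\setminus\BB_j\subseteq\BB_\star$. By \eqref{eq:mon},
\[
\eta_\circ\le\C{mon}\eta_\star\le\C{mon}\kappa\,\eta_\ell\le\varepsilon\eta_j .
\]
We apply Proposition~\ref{prop:loc} to $\TT_j\preceq\TT_\circ$ and to $\TT_j\preceq\TT_{j+n}$. It shows that the elements which violate the first condition in $\RR_j$ contribute at most $4\varepsilon^2\eta_j^2$ to $\eta_j^2$, and that the same is true for the second condition. Hence
\begin{equation}\label{eq:Rj}
\eta_j(\TT_j\setminus\RR_j)^2\le8\varepsilon^2\eta_j^2=(1-\theta)\,\eta_j^2 .
\end{equation}
By \eqref{eq:minimal}, it follows that $\#\MM_j\le\C{min}\#\RR_j$.

\noindent\textbf{Step 2:} We count the pairs $(j,T)$ with $T\in\RR_j$. By \eqref{eq:ball}, at most $C(r)\#\BB_\star$ elements $T\in\F$ satisfy $\delta(T,\BB_\star)\le r$. For each of them, at most $C(r)$ elements $Q\in\F$ satisfy $\delta(T,Q)\le r$. Since the sets $\BB_j$ increase, each $Q$ lies in $\BB_{j+n}\setminus\BB_j$ for at most $n$ indices $j$. Consequently,
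\[
\sum_{j=0}^\ell\#\RR_j\le n\,C(r)^2\,\#\BB_\star=n\,C(r)^2\,(\#\TT_\star-\#\TT_0).
\]
With (R2), this proves (ii) with $\C{opt}:=\C{clos}\C{min}\,n\,C(r)^2$.

\noindent\textbf{Step 3:} We deduce (iv). Let $M:=\#\TT_\ell-\#\TT_0$. If $M=0$, then $\eta_\ell=\eta_0\le\|u\|_{\mathbb A_s}$. Otherwise, let $N:=\lceil M/\C{opt}\rceil-1$. Then $\C{opt}N<M$, so that (ii) gives $\kappa\eta_\ell<\eta_\star$ for all $\TT_\star\in\T$ with $\#\TT_\star-\#\TT_0\le N$. Thus $\kappa\eta_\ell\le(N+1)^{-s}\|u\|_{\mathbb A_s}$, and it remains to note that $M+1\le2\C{opt}(N+1)$.\qed

\subsection{Proof of Theorem~\ref{thm:main}(iii)}
First, let $\TT_\star\in\T$ and $V\in\XX_\star$. By \eqref{eq:releff}, the hypothesis implies $\eta_\star\le\C{eff}\C{rel}\Lambda\,\eta_\ell$. Starting from $\TT_\star$, we refine $m$ times, each time marking all elements. By Lemma~\ref{lem:linear} with $\theta=1$, a fixed $m=m(\Lambda)$ suffices to bring the estimator below $\kappa\eta_\ell$. Then (ii) and (R2) give $\#\TT_{\ell+1}\le(1+\C{opt}\C{son}^m)\#\TT_\star$.

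The next lemma reduces the case $V\in\ZZ_\star$ to the one just treated.

\begin{lemma}\label{lem:competitor}
For every T-mesh $\TT_\star$, there is $\TT_\circ\in\T$ with $\#\TT_\circ\lesssim\#\TT_\star$ and $\ZZ_\star\subseteq\XX_\circ$ such that $\osc_\circ(V)\le\osc_\star(V)$ for all $V\in\ZZ_\star$.
\end{lemma}

\begin{proof}
Starting from $\TT_0$, go through $\BB_\star$ in order of increasing level, and refine each element that has not yet been bisected. By (R2), this gives an admissible mesh $\TT_\bullet\succeq\TT_\star$ with $\#\TT_\bullet\lesssim\#\TT_\star$. Let $\TT_\circ\in\T$ be obtained by bisecting all elements of $\TT_\bullet$ exactly $m$ times, with a constant $m>n_0$ to be chosen.

Let $V\in\ZZ_\star$ and $T\in\TT_\circ$. Let $T'\in\TT_\bullet$ contain $T$, and put $k:=\level(T')$. The elements of $\TT_{\uni{k+1}}$ that intersect $T'$ form a box $\omega$. By (M2) with $m_0=1$, each of them is contained in an element of $\TT_\bullet$. Hence $V|_\omega$ is a tensor-product spline of maximal smoothness on this grid. Expand it in the B-splines of level $k+1$ that overlap $\omega$. A B-spline with non-zero trace on a facet of $\widehat\Omega$ can overlap $\omega$ only if $\omega$ reaches this facet. Its coefficient is then zero, since $V$ vanishes there and the non-zero traces are locally linearly independent. So there is $Y\in\XX_{\uni{k+1}}$ with $Y=V$ on $\omega$.

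The patch $\pi_\circ^{n_0}(T)$ has diameter $\lesssim h_{k+m}$. It therefore lies in $\omega$ if $m$ is a sufficiently large constant. By (S3) and \eqref{eq:coarse}, we get $J_\circ V=J_\circ Y=Y=V$ on $T$. As $T$ is arbitrary, $V\in\XX_\circ$. Finally, $\jmp(V)$ vanishes inside the elements of $\TT_\star$, and subdivision increases neither the weights nor the best approximation errors in the oscillations.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:sharp}}
Let $k$ be large, and let $V_k\in\XX_{\uni{k+1}}\setminus\XX_{\uni k}$ be a B-spline with simple knots. Its support consists of $\prod_i(p_i+1)$ elements. Bisecting only their ancestors gives a T-mesh with $\lesssim k$ elements on which $V_k$ is piecewise polynomial. By Lemma~\ref{lem:competitor}, $V_k\in\XX_\star$ for some $\TT_\star\in\T$ with $\#\TT_\star\lesssim k$. We choose $\ff=0$ and $f=-\Delta u$ with
\[
u(t)=V_k(t)+\lambda\prod_{i=1}^d\sin(\pi t_i/N_i).
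\]

Let $\theta=1$ and $\lambda>0$. Since $f$ is not a polynomial on any open set, all indicators are positive on every mesh. Thus $\TT_\ell=\TT_{\uni\ell}$ for all $\ell$. As $\lambda\to0$, we have $\eta_\star\to0$, while $\eta_k$ stays away from zero by \eqref{eq:releff}. Hence $\eta_\star\le\kappa\eta_k$ for small $\lambda$, although $\#\TT_k=2^k\#\TT_0$.

Now let $\theta$ be arbitrary and $\lambda=0$, so that $\eta_\star=0$. Each step raises the maximal level by at most one. For $j\le k$, we thus have $u\notin\XX_j$ and $\MM_j\ne\emptyset$. It follows that $\sum_{j\le k}\#\TT_j\ge k^2/2$. In both cases, letting $k\to\infty$ concludes the proof.\qed

\section{Generalizations}\label{sec:general}

\subsection{Standard FEM in arbitrary dimension}\label{sec:fem}
Let $\Omega\subset\R^d$, $d\ge2$, be a polyhedral Lipschitz domain, and let $\gamma$ be the identity. Let $\TT_0$ be a conforming simplicial mesh with the matching condition of \cite{Ste08}. Let $\F$ consist of all simplices generated by newest vertex (Maubach--Traxler) bisection, with their generation as level, and let $\T$ be the set of conforming refinements of $\TT_0$. The routine $\refine$ returns the coarsest conforming refinement in which the marked simplices are bisected. Let $\XX_\bullet\subset H^1_0(\Omega)$ be the Lagrange space of a fixed degree $p\ge1$.

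\begin{theorem}\label{thm:fem}
In this setting, Theorem~\ref{thm:main} holds for problem~\eqref{eq:problem} and every $0<\theta<1$, where {\rm(iii)} refers to $\TT_\star\in\T$ and $V\in\XX_\star$.
\end{theorem}

\begin{proof}
We check the properties used in Section~\ref{sec:proof}. The estimate \eqref{eq:releff} is standard; see \cite{CKNS08,FFP14}. Properties (M1), (M2), and (S1) follow from shape regularity and conformity, and (S2) is obvious. The uniform meshes are conforming by \cite{Ste08}, and the lattice property in (R1) is found in \cite{DKS16} for $d=2$ and in \cite{DST23} in general. For (R2), see \cite{BDD04,Ste08,GSS14}.

For each interior Lagrange node $z$ with basis function $\phi_z$, choose $T_z\in\TT_\bullet$ with $z\in T_z$. Let $\psi_z$ be the polynomial of degree $p$ with $\int_{T_z}\psi_zP\,dx=P(z)$ for all polynomials $P$ of degree $p$. Put $J_\bullet v:=\sum_z(\int_{T_z}\psi_zv\,dx)\,\phi_z$. Scaling gives (S3) with $n_0=1$. In the situations of (S4) and (S5), the function in question is a polynomial of degree $p$ on $T_z$ for all interior nodes $z\in T$, and it vanishes at the boundary nodes in $T$, if there are any. Hence $J_\bullet$ preserves all its nodal values on $T$.
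\end{proof}

\subsection{Inexact solvers}
The criterion \eqref{eq:bulk} enters the proof only through Lemma~\ref{lem:linear}, and \eqref{eq:minimal} only through \eqref{eq:Rj}. The two conditions may therefore hold with different parameters $\theta_1,\theta_2\in(0,1)$.

This covers inexact solvers. Suppose that the marking uses the indicators $\widetilde\eta_\ell$ of some $\widetilde U_\ell\in\XX_\ell$ with $\|U_\ell-\widetilde U_\ell\|_{H^1}\le\lambda\widetilde\eta_\ell$. By \eqref{eq:rho}, we have $|\eta_\ell(\cS)-\widetilde\eta_\ell(\cS)|\le\mu\widetilde\eta_\ell$ for all $\cS\subseteq\TT_\ell$, with $\mu\lesssim\lambda$. If $2\mu<\min\{\sqrt\theta,1-\sqrt\theta\}$, then \eqref{eq:bulk} and \eqref{eq:minimal} hold for the exact indicators with
\[
\sqrt{\theta_1}=\frac{\sqrt\theta-\mu}{1+\mu}\qquad\text{and}\qquad\sqrt{\theta_2}=\frac{\sqrt\theta+\mu}{1-\mu},
\]
respectively. Thus Theorems~\ref{thm:main} and~\ref{thm:fem} persist for every $0<\theta<1$ and sufficiently small $\lambda$.

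\subsection{The maximum strategy}
In the setting of Section~\ref{sec:fem}, let $\LL=-\Delta$, $\ff=0$, and $p=1$. For $0<\vartheta\le1$, mark all $T\in\TT_\ell$ with $\eta_\ell(T)\ge\vartheta\max_{T'\in\TT_\ell}\eta_\ell(T')$, and stop if $\eta_\ell=0$. As in \cite{Li26}, bisect each marked simplex a fixed number of times, such that each of its facets receives an interior vertex. This changes only the constants in (R2). Li shows that
\begin{equation}\label{eq:li}
\eta_\ell(\MM_\ell)^2\lesssim\EE_\ell-\EE_{\ell+1},\quad\text{where }\EE_\ell:=\|\nabla(u-U_\ell)\|^2+\sum_{T\in\TT_\ell}|T|^{2/d}\|f\|^2_{L^2(T)}\simeq\eta_\ell^2,
\end{equation}
and deduces optimal rates. (His indicators are elementwise equivalent to ours, and the following proof applies to either choice.)

\begin{theorem}
For every $0<\vartheta\le1$ and $d\ge2$, this algorithm satisfies Theorem~\ref{thm:main}{\rm(ii)}.
\end{theorem}

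\begin{proof}
Let $\varepsilon:=1/4$, and choose $r$ and $\kappa$ as in Section~\ref{sec:count}. Let $\ell_i$ be the first index with $\EE_{\ell_i}\le2^{-i}\EE_0$, or $\ell_i:=\infty$ if there is none. There is a fixed $n$ such that $\eta_{\ell_{i+n}}\le\varepsilon\eta_j$ whenever $\ell_i\le j<\ell_{i+1}$ and $\ell_{i+n}<\infty$. For $\ell_i<\infty$, let
\[
\RR^i:=\{Q\in\F:\delta(Q,\BB_\star)\le r\ \text{ and }\ \delta(Q,\BB_{\ell_{i+n}}\setminus\BB_{\ell_i})\le r\}.
\]
We drop the second condition if $\ell_{i+n}=\infty$, which concerns at most $n$ values of $i$. As in Step~2 of Section~\ref{sec:count}, we have $\sum_i\#\RR^i\lesssim\#\BB_\star$.

Let $j\le\ell$ and $\ell_i\le j<\ell_{i+1}$. As in \eqref{eq:Rj}, the set $\TT_j\cap\RR^i$ carries at least half of $\eta_j^2$. Thus each marked element satisfies $\eta_j(T)^2\ge\vartheta^2\eta_j^2/(2\#\RR^i)$. With \eqref{eq:li} and $\EE_j>2^{-i-1}\EE_0$, we obtain
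\[
\#\MM_j\lesssim\#\RR^i\,\frac{\EE_j-\EE_{j+1}}{2^{-i}\EE_0}.
\]
The sum over these indices $j$ telescopes and is bounded by a multiple of $\#\RR^i$. Summation over $i$ and (R2) conclude the proof.
\end{proof}

If marked simplices are bisected only once, \eqref{eq:li} is not available. In that case, \cite{Li26} obtains optimal rates up to a logarithmic factor, and we do not know whether the maximum strategy is instance optimal.

\end{document}
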